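# Moment Screening and Agnostic Learning of Threshold Functions under Smoothed Product Distributions

Claude

*Autonomous unpublished manuscript*

## Abstract

A smoothed model of learning, in which the means of a product distribution on $\{-1,1\}^n$ are randomly perturbed once, was proposed by Kalai and Teng (2008), who asked what can be learned agnostically in it. Decision trees can be. For halfspaces, the known algorithms with error $\mathrm{opt}+\varepsilon$ take time $n^{\mathrm{poly}(1/\varepsilon)}$, just as they do without the perturbation. We show that the exponent of $n$ need not depend on the accuracy. With arbitrary labels, every Boolean function of $k$ polynomial threshold functions of degree $d$ can be matched to within $\varepsilon$, from random examples, in time $\Gamma\cdot n^{O(d)}$, where $\Gamma$ does not depend on $n$. The main tool is a two-round moment screening procedure, which selects a subspace of bounded dimension that captures all influential directions of an arbitrary regression function. Our bound on $\Gamma$ is doubly exponential in a power of $k/\varepsilon$. An exponential dependence on $1/\varepsilon^2$ is shown to be necessary for statistical query algorithms.

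## 1 Introduction

Classification rules are often fitted to data with a very large number of binary features and no trustworthy model for the labels. Agnostic learning formalizes this situation. The labels are arbitrary, and the goal is a classifier whose error is at most $\mathrm{opt}+\varepsilon$, where $\mathrm{opt}$ is the smallest error in a reference class. The basic reference classes are halfspaces, their intersections, and polynomial threshold functions (PTFs). Few examples are needed for these classes, so the difficulty is computational.

There is a substantial literature on this problem under product distributions. Kalai, Klivans, Mansour and Servedio (2008) learned halfspaces under the uniform distribution in time $n^{O(1/\varepsilon^4)}$. The exponent improves to $\tilde O(1/\varepsilon^2)$ by Diakonikolas et al. (2010a). The method extends to all product distributions (Blais, O'Donnell and Wimmer, 2010) and to PTFs (Diakonikolas et al., 2010b). In each case the exponent of $n$ grows as $\varepsilon$ decreases, and under the uniform distribution statistical query algorithms cannot avoid this (Dachman-Soled et al., 2015). Fully polynomial time is possible for halfspaces if one accepts error $\mathrm{opt}^{\Omega(1)}+\varepsilon$ (Chandrasekaran et al., 2025).

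To get past such barriers, Kalai and Teng (2008) fixed the target first and then perturbed the means of the features at random. They asked whether agnostic learning is possible in this setting. Kalai, Samorodnitsky and Teng (2009) gave an affirmative answer for decision trees, by finding all large Fourier coefficients of low degree. That approach needs a sparse Fourier approximation, which even the majority function lacks. To our knowledge, it has remained open whether smoothing helps for halfspaces.

Three other lines of work are close. Diakonikolas et al. (2024) obtained error $\mathrm{opt}+\varepsilon$ for Gaussian multi-index models, in time a fixed polynomial in $n$, by using membership queries. Cornacchia, Mikulincer and Mossel (2025) showed that a random shift of the inputs helps when the labels themselves have low-dimensional structure. Chandrasekaran et al. (2024) and Diakonikolas and Kane (2026) studied a different kind of smoothing, which weakens the benchmark $\mathrm{opt}$.

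In this paper, we show that functions of $k$ PTFs of degree $d$ are agnostically learnable in the smoothed model in time $\Gamma\cdot n^{O(d)}$ (Theorem 3). No queries are made, the labels are unrestricted, and the benchmark is the exact optimum. For halfspaces and intersections of $k$ halfspaces, the exponent of $n$ is an absolute constant.

We screen directions rather than individual Fourier coefficients. The first round is a version of the principal Hessian directions of Li (1992). It can miss a relevant direction for every value of the perturbation. Our main technical result is that one further round, which computes higher moments only along the selected directions, misses nothing. Following Fan and Lv (2008), we call this a sure screening property. The selected dimension is bounded by total energy divided by the squared threshold, as in the bound of Fan, Feng and Song (2011, Theorem 2) for selected variables. The screening step is then combined with agnostic boosting in the manner of Feldman (2010).

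Section 2 introduces the screening procedure, and Section 3 states its properties. Section 4 gives the learning algorithm and the main theorem. A discussion follows in Section 5, and all proofs are collected in Section 6.

## 2 Moment screening

We observe independent copies of $(X,Y)\in\{-1,1\}^n\times\{-1,1\}$. The coordinates of $X$ are independent with mean vector $\mu$, and $E(Y\mid X=x)=g(x)$. We identify a function on the cube with its multilinear extension and write $\partial_S=\prod_{i\in S}\partial_i$. Inner products and $L_p$ norms of functions refer to the law of $X$. We write $|\cdot|$ for the Euclidean or Frobenius norm and $\|\cdot\|$ for the operator norm. For now $\mu$ is treated as known. Theorem 3 removes this assumption.

Put
$$\psi_S(x)=\prod_{i\in S}\frac{x_i-\mu_i}{1-\mu_i^2},\qquad\text{so that}\qquad E\,Y\psi_S(X)=\partial_Sg(\mu).$$
Let $\mathcal H_\ell$ be the Euclidean space of vectors $u=(u_S)_{|S|=\ell}$. We identify $u$ with the polynomial $\sum_Su_S\psi_S$, and define
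$$\partial_u=\sum_Su_S\partial_S,\qquad u\diamond v=\sum_{S\cap R=\emptyset}u_Sv_R\,\psi_{S\cup R}.$$
The product $\diamond$ is commutative and associative. It is the ordinary product when the factors involve disjoint sets of variables.

Fix integers $D\ge2$ and $1\le\ell\le D$. For $j\ge0$, define the linear map
$$A_j(x):\mathcal H_\ell\to(\mathbb R^n)^{\otimes j},\qquad A_j(x)u=\nabla^j\partial_ug(x).$$
For $v\in\mathcal H_j$,
$$|\langle g,u\diamond v\rangle|=\Big|\sum_Rv_R\,\partial_R\partial_ug(\mu)\Big|\le|A_j(\mu)u|\,|v|.\tag{1}$$
We say that a subspace $U\subset\mathcal H_\ell$ is *$\eta$-sufficient for $g$* if
$$|A_j(\mu)u|\le\eta|u|\qquad\text{for all }u\perp U\text{ and }0\le j\le D.$$
Estimating $A_D(\mu)$ in full takes time $n^{D+\ell}$. Instead, for a threshold $\tau$, we use the following two rounds.

*Round 1.* Estimate $A_1(\mu)$ to Frobenius error $\tau/2$. Let $V\subset\mathbb R^n$ be spanned by the left singular vectors of the estimate with singular value above $\tau/2$.

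*Round 2.* For $0\le j\le D$, estimate $P_V^{\otimes j}A_j(\mu)$ to Frobenius error $\tau$, where $P_V$ is the orthogonal projection onto $V$. Its entries are
$$E\,Y(\psi_S\diamond v_1\diamond\cdots\diamond v_j)(X),\tag{2}$$
with $v_1,\dots,v_j$ ranging over an orthonormal basis of $V$. Let $U\subset\mathcal H_\ell$ be the span of the rows of all these estimates.

**Example.** Let $\ell=1$ and $4g=x_5x_1x_3+x_6x_1x_4+x_7x_2x_3+x_8x_2x_4$. Take
$$u=\mu_2\mu_4e_5-\mu_2\mu_3e_6-\mu_1\mu_4e_7+\mu_1\mu_3e_8.$$
Then $4\partial_ug=(\mu_2x_1-\mu_1x_2)(\mu_4x_3-\mu_3x_4)$. Thus $A_0(\mu)u$ and $A_1(\mu)u$ vanish for every $\mu$, whereas $A_2(\mu)u\ne0$ for almost every $\mu$. This is the classical phenomenon of an identically singular Hessian (Gordan and Noether, 1876). It shows that a random perturbation does not make the first two moments sufficient.

## 3 Screening Properties

### 3.1 Preliminaries

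The smoothed model consists of two conditions, with a fixed $c\in(0,1/4]$.

**A.** The function $g:\{-1,1\}^n\to[-1,1]$ and the vector $\bar\mu\in[-1+2c,1-2c]^n$ are arbitrary and nonrandom.

**B.** The vector $\mu$ is drawn once, uniformly from the box $\bar\mu+[-c,c]^n$.

Let $Q=[-1+c,1-c]^n$ and $K=\{(D+1)!\,(4/c)^{2D+1}\}^{1/2}$. When $h\le c/2$ and $c/h$ is an integer, we divide the box into cubical *cells* of side $2h$. Conditionally on its cell, $\mu=\nu+h\xi$, where $\nu$ is the center and $\xi$ is uniform on $[-1,1]^n$. Square brackets denote contraction of tensor indices with vectors of $\mathbb R^n$.

We use three elementary facts, verified in Section 6.

**Fact 1.** For $x\in Q$ and $j\le D+1$, we have $|A_j(x)|\le K$. Consequently, $A_j$ is $K$-Lipschitz on $Q$ for $j\le D$.

**Fact 2.** Conditionally on the cell, for $1\le j\le D$,
$$E|A_j(\mu)-A_j(\nu)|^2\le K^2h^2,\qquad E\big|A_{j-1}(\mu)-A_{j-1}(\nu)-hA_j(\nu)[\xi]\big|^2\le K^2h^4.$$

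**Fact 3.** For $u\in\mathcal H_j$, we have $\|u\|_2\le c^{-j/2}|u|$. If $u_b\in\mathcal H_{\ell_b}$ and $\sum_b\ell_b=j$, then $|u_1\diamond\cdots\diamond u_r|\le\sqrt{j!}\prod_b|u_b|$.

### 3.2 Sure screening

The first theorem concerns population moments. Its threshold does not depend on $n$, and its conclusion is uniform in $u$ and $V$, which may therefore depend on $\mu$ and on the data.

**Theorem 1.** *Suppose that Conditions A and B hold. Let $\eta,\delta\in(0,1/2)$ and $\tau=(\eta\delta/K)^{D^{CD}}$, where $C$ is a sufficiently large absolute constant. With probability at least $1-\delta$ over $\mu$, the following holds. Whenever a subspace $V\subset\mathbb R^n$ and a vector $u\in\mathcal H_\ell$ with $|u|\le1$ satisfy*
$$\|P_{V^\perp}A_1(\mu)\|\le\tau,\qquad|P_V^{\otimes j}A_j(\mu)u|\le\tau\quad(0\le j\le D),\tag{3}$$
*we have $|A_j(\mu)u|\le\eta$ for all $0\le j\le D$.*

### 3.3 Controlling the selected dimension

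A sufficient subspace is useful only if it is small. The next theorem bounds its dimension and the cost of finding it. Part (ii) treats a function that we can evaluate ourselves. It adapts the influence-matrix method of Diakonikolas et al. (2024).

**Theorem 2.** *Let $\eta,\delta\in(0,1/2)$.*

*(i) Under Conditions A and B, there is $\Gamma=(K/(\eta\delta))^{D^{O(D)}}$ such that the two rounds can be run with $\Gamma n^{\ell+1}$ examples in time $\Gamma n^{O(\ell)}$. With probability at least $1-2\delta$, the output $U$ is $\eta$-sufficient for $g$ and $\dim U\le\Gamma$.*

*(ii) Let $\mu\in Q$, and let $m:\{-1,1\}^n\to[-1,1]$ be given by an evaluation oracle. In time $(Kn^\ell/(\eta\delta))^{O(1)}$ one can find, with probability at least $1-\delta$, a subspace of dimension $(K/\eta)^{O(1)}$ that is $\eta$-sufficient for $m$.*

Running times count operations on real numbers, with spectral decompositions taking polynomial time.

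## 4 Agnostic Learning

### 4.1 Approximation by products

Let $\mathcal C_{d,k}$ be the class of functions
$$f=\Psi(\operatorname{sgn}p_1,\dots,\operatorname{sgn}p_k),$$
where the $p_b$ are polynomials of degree at most $d$, the map $\Psi:\{-1,1\}^k\to\{-1,1\}$ is arbitrary, and $\operatorname{sgn}0=1$. Put $\mathrm{opt}(\mu)=\min_{f\in\mathcal C_{d,k}}P(f(X)\ne Y)$. The minimizer may depend on $\mu$.

An *atom* is a function $\pm u_1\cdots u_r$ of total degree at most $D$, whose factors involve disjoint sets of variables and satisfy $u_b\in\mathcal H_{\ell_b}$, $1\le\ell_b\le d$ and $|u_b|\le1$. The empty product is allowed.

General $\diamond$-products are reduced to atoms by color coding (Alon, Yuster and Zwick, 1995). Color the coordinates independently and uniformly with $r$ colors, and let $u_b'$ keep the monomials of $u_b$ whose variables all have color $b$. If the total degree is $j$, then
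$$u_1\diamond\cdots\diamond u_r=r^j\,E(u_1'\cdots u_r').\tag{4}$$

**Lemma 1.** *Let $\varepsilon\in(0,1/2)$. There are $D\le(k/\varepsilon)^{C(d,c)}$ and $\omega\le\exp(D^{O(1)})$, with $D\ge\max(d,2)$ and $\omega\ge1$, such that the following holds. For every $\mu\in Q$ and $f\in\mathcal C_{d,k}$, some convex combination $f_0$ of atoms satisfies $\|f-\omega f_0\|_1\le\varepsilon/4$.*

### 4.2 Description of the algorithm

Take $D$ and $\omega$ from Lemma 1, and set
$$\gamma=\frac{\varepsilon}{2\omega},\qquad\eta=\frac{\gamma}{4D\sqrt{D!}},\qquad\gamma'=\frac{\gamma}{4(D\sqrt R)^D},$$
where $R$ is the sum of the two dimension bounds in Theorem 2. Let $\operatorname{clip}$ denote truncation to $[-1,1]$.

**Step 1.** For each $\ell\le d$, use moment screening to find a subspace that is $\eta$-sufficient for $g$. Set $m=0$.

**Step 2.** For each $\ell\le d$, use Theorem 2(ii) to find a subspace that is $\eta$-sufficient for the current $m$. Let $U_\ell$ be its sum with the subspace from Step 1, and choose an orthonormal basis of $U_\ell$.

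**Step 3.** For each tuple of basis elements of total degree at most $D$, form candidate atoms from independent random colorings as in (4). Include their negatives and the constants $\pm1$. Estimate $E(Y-m(X))\phi(X)$ to within $\gamma'/4$ for every candidate $\phi$. If some estimate is at least $3\gamma'/4$, replace $m$ by $\operatorname{clip}(m+\gamma'\phi/(2K^2))$ and return to Step 2.

**Step 4.** Estimate $E(Y-m(X))\operatorname{sgn}m(X)$ to within $\varepsilon/4$. If the estimate is at most $-\varepsilon/2$, replace $m$ by $\operatorname{clip}(m-\frac\varepsilon4\operatorname{sgn}m)$ and return to Step 2. Otherwise, output $\operatorname{sgn}m$.

The predictor $m$ depends on $\mu$, so Theorem 1 cannot be applied to the residual $g-m$. This is why $g$ and $m$ are screened separately. Steps 3 and 4 correspond to the multiaccuracy and calibration conditions of Gopalan et al. (2023).

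### 4.3 Error and running time

**Theorem 3.** *Suppose that Conditions A and B hold, with $\bar\mu$ and $\mu$ unknown. Given $d,k,c$ and $\varepsilon,\delta\in(0,1/2)$, an algorithm using only random examples outputs a classifier $\hat f$ such that*
$$P(\hat f(X)\ne Y)\le\mathrm{opt}(\mu)+\varepsilon$$
*with probability at least $1-\delta$ over $\mu$, the examples and its own randomness. Its running time, and the time to evaluate $\hat f$, are at most*
$$(2/\delta)^{\exp\{(k/\varepsilon)^{C}\}}\cdot n^{O(d)},$$
*where $C=C(d,c)$ and the constant in $O(d)$ is absolute.*

For fixed $d,k,c$ and $\delta$, the running time is therefore polynomial even for an excess error $\varepsilon=(\log\log n)^{-1/C}$ that tends to zero.

The dependence on $\varepsilon$ cannot be made polynomial by statistical query algorithms, which see the data only through approximate expectations of $[-1,1]$-valued functions of $(X,Y)$.

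**Proposition 1.** *Let $\bar\mu=0$, $\varepsilon\le1/16$ and $n\ge\varepsilon^{-2}$. Suppose that an algorithm makes $q$ statistical queries of tolerance $\tau\le\varepsilon$ and, for every $g$, attains error $\mathrm{opt}(\mu)+\varepsilon$ for halfspaces with probability at least $1/2$. Then $(q+1)/\tau^2\ge2^{\lfloor1/(256\varepsilon^2)\rfloor-2}$.*

## 5 Discussion

We have shown that a single random perturbation of the feature means removes the accuracy from the exponent of $n$ in agnostic learning of threshold functions. The reference class enters only through Lemma 1. The same algorithm therefore applies to any class approximated by bounded combinations of atoms.

The classifier is improper, and the constants are too large for practical use. The second exponential in Theorem 3 arises because the threshold is raised to a power at each order of differentiation. We do not know whether a singly exponential bound, in line with Proposition 1, can be attained.

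## 6 Proofs

*Verification of Facts 1–3.* Parseval's identity under the product distribution with mean $x\in Q$ gives
$$\sum_S(\partial_Sg(x))^2\prod_{i\in S}(1-x_i^2)\le1.$$
Since $1-x_i^2\ge c$, for every $j$ we have
$$|A_j(x)|^2\le j!\binom{j+\ell}{\ell}c^{-j-\ell}\le j!\,(2/c)^{j+\ell}.$$
This proves Fact 1, since $A_{j+1}$ is the derivative of $A_j$.

The entries of $A_j(\nu+h\xi)$ are multilinear in $\xi$, so their homogeneous parts are orthogonal. The part of degree $t$ has second moment
$$(h^2/3)^t\,|A_{j+t}(\nu)|^2/t!\le j!\,(4/c)^{j+\ell}\{4h^2/(3c)\}^t.$$
Summing over $t\ge1$ gives the first bound in Fact 2. Summing over $t\ge2$, with $j-1$ in place of $j$, gives the second.

The first part of Fact 3 follows from orthogonality of the $\psi_S$. For the second, each coefficient of the product is a sum over at most $j!$ ordered partitions, and the Cauchy–Schwarz inequality applies. $\Box$

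Theorem 1 rests on two lemmas. For a tensor $T$ of order $j$, let
$$\|T\|_\vee=\max_{|w_1|,\dots,|w_j|\le1}|T[w_1,\dots,w_j]|.$$
The first lemma controls this norm, and the second passes from it to the Frobenius norm. The exceptional sets of $\mu$ below are semialgebraic, hence measurable.

Both proofs use the following construction. Given a cell and $\theta>0$, let $W_\theta\subset\mathbb R^n$ be spanned by the singular vectors of the map $v\mapsto A_j(\nu)[v]$ with singular value above $\theta$. By Fact 1,
$$\dim W_\theta\le K^2/\theta^2,\qquad|A_j(\nu)[v]|\le\theta|v|\quad\text{for }v\perp W_\theta.\tag{5}$$
When an upper bound on $h$ is prescribed, we take the largest $h$ satisfying it for which $c/h$ is an integer. This loses at most a factor of two.

**Lemma 2.** *Let $2\le j\le D$ and $\eta,\delta\in(0,1/2)$. There is $\tau=(\eta\delta/K)^{O(j^2)}\le\eta/2$ such that, with probability at least $1-\delta$, every $V$ and $|u|\le1$ with*
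$$\|P_{V^\perp}A_1(\mu)\|\le\tau,\qquad|P_V^{\otimes j}A_j(\mu)u|\le\tau,\qquad\max_{1\le i<j}\|A_i(\mu)u\|_\vee\le\tau$$
*satisfy $\|A_j(\mu)u\|_\vee\le\eta$.*

*Proof of Lemma 2.* We attach to each exceptional $\mu$ a direction from a short list. We then show that a short line segment in that direction contains few well-separated exceptional points.

Put $\theta=\eta/(8j^2)$ and $k_0=K^2/\theta^2$. Take $h\le\theta\sqrt\delta/(2K)$ and condition on the cell. By Fact 2,
$$|A_j(\mu)-A_j(\nu)|\le\theta\tag{6}$$
with probability at least $1-\delta/4$.

*A list of directions.* Suppose that (6) holds and that $u,V$ violate the lemma. Write $T=A_j(\mu)u$, and choose unit vectors on which $|T|$ exceeds $\eta$. Replace them one at a time by their projections onto $V$. The final value is at most $\tau\le\eta/2$ in absolute value. By symmetry of $T$, there are therefore $z\in V^\perp$ and $w_1,\dots,w_{j-1}$, all of norm at most one, with
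$$|T[z,w_1,\dots,w_{j-1}]|\ge\eta/(2j).$$
By (5) and (6), projecting all the $w_b$ onto $W_\theta$ changes this by at most $2j\theta=\eta/(4j)$. Expanding in an orthonormal basis of $W_\theta$, we find basis vectors $e_1,\dots,e_{j-1}$, possibly repeated, with
$$|T[z,e_1,\dots,e_{j-1}]|\ge\eta/(4jk_0^{j/2}).$$

For independent random signs $\sigma_b$ and $y=\sum_b\sigma_be_b$, polarization gives
$$(j-1)!\,T[z,e_1,\dots,e_{j-1}]=E\,\sigma_1\cdots\sigma_{j-1}T[z,y,\dots,y].$$
Since $(j-1)!\ge\{(j-1)/3\}^{j-1}$, some $w=y/(j-1)$ satisfies
$$|T[z,w,\dots,w]|\ge\beta:=\frac{\eta}{4j(9k_0)^{j/2}}.$$
Here $|w|\le1$, and $w$ belongs to a list of at most $(2k_0)^j$ vectors determined by the cell.

Fix $w$ in the list. Let $\mathcal B_w$ be the set of points $x$ in the cell for which there are $u,z$ of norm at most one with
$$|A_1(x)^Tz|\le\tau,\qquad\max_{1\le i<j}\|A_i(x)u\|_\vee\le\tau,\qquad|(A_j(x)u)[z,w,\dots,w]|\ge\beta.\tag{7}$$
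It suffices to prove that $P(\mu\in\mathcal B_w)\le p_0:=\delta/\{2(2k_0)^j\}$. Set
$$M=\Big\lfloor\frac{64K^2}{\beta^2}\Big\rfloor+1,\qquad\rho=\frac{\beta}{16KM},\qquad N=\Big\lceil\frac{4M}{p_0^2}\Big\rceil,\qquad L=\frac{16j^2K^2}{\beta^2p_0^2},$$
$$s=\frac1N\min\Big(\rho,\frac h{2L}\Big),\qquad\tau=\frac{\rho s^j}{8\,j!}.$$
This $\tau$ has the stated order.

*Few exceptional points on a line.* Let $|\tilde w|\le1$ and $|\tilde w-w|\le\beta/(2jK)$. Suppose that the points $x_a=x_0+as\tilde w$, $0\le a\le N$, lie in the cell. We claim that fewer than $M$ of them belong to $\mathcal B_w$.

Otherwise, choose $M$ of them, with witnesses $u_a,z_a$ as in (7). For distinct chosen indices $a,b$, put $t=(a-b)s$, so that $s\le|t|\le\rho$. Taylor's formula at $x_b$ gives
$$(A_1(x_a)u_b)[z_a]=\sum_{i=1}^j\frac{t^{i-1}}{(i-1)!}(A_i(x_b)u_b)[z_a,\tilde w,\dots,\tilde w]+\Delta,\qquad|\Delta|\le\frac{K|t|^j}{j!}.$$
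The left side is at most $\tau$ in absolute value, by (7) at $x_a$. The terms with $i<j$ total at most $3\tau$, by (7) at $x_b$. Hence
$$|(A_j(x_b)u_b)[z_a,\tilde w,\dots,\tilde w]|\le\frac{4(j-1)!\,\tau}{s^{j-1}}+\frac{K\rho}{j}\le K\rho.$$
For $a=b$, the same quantity is at least $\beta/2$.

Define $H:\mathcal H_\ell\to\mathbb R^n$ by $Hu=(A_j(x_0)u)[\,\cdot\,,\tilde w,\dots,\tilde w]$, so that $|H|\le K$. Let $G$ be the $M\times M$ matrix with entries $z_a^THu_b$. By Fact 1, replacing $x_b$ by $x_0$ changes each entry by at most $K\rho$. In absolute value, the diagonal entries of $G$ are thus at least $\beta/4$, and the others are at most $\beta/(8M)$. Every singular value of $G$ is at least $\beta/8$, so
$$|\det G|\ge(\beta/8)^M.$$

On the other hand, the vectors $z_a$ span a parallelepiped of volume at most one, and so do the vectors $u_b$. Hence $|\det G|$ is at most the product of the $M$ largest singular values of $H$. Their squares sum to at most $K^2$, so
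$$|\det G|\le(K^2/M)^{M/2}.$$
These bounds force $M\le64K^2/\beta^2$, a contradiction.

*Averaging over lines.* Translations do not preserve the cell, so we slow them down near its boundary. Let $\chi(y)=\min\{1,L(1-|y|)\}$ and $\tilde w_i=w_i\chi(\xi_i)$. Then $|\tilde w|\le1$ and $E|\tilde w-w|^2\le1/L$.

For $0\le t\le1/(2L)$, the map $\xi\mapsto\xi+t\tilde w$ is a bijection of $[-1,1]^n$ with Jacobian $J=\prod_i\{1+tw_i\chi'(\xi_i)\}$. Since $E\chi'(\xi_i)=0$, we have $EJ^2\le e^{t^2L^2}<2$. Take $t=as/h$. A change of variables and the Cauchy–Schwarz inequality give
$$P(\mu\in\mathcal B_w)^2\le2P(\mu+as\tilde w\in\mathcal B_w),\qquad1\le a\le N.$$
Average over $a$, and apply the claim with $x_0=\mu$. We obtain
$$P(\mu\in\mathcal B_w)^2\le\frac{2M}N+2P\Big(|\tilde w-w|>\frac\beta{2jK}\Big)\le\frac{2M}N+\frac{8j^2K^2}{\beta^2L}\le p_0^2.\qquad\Box$$

**Lemma 3.** *Let $2\le j\le D$ and $\eta,\delta\in(0,1/2)$. There is $\tau=(\eta\delta/K)^{O(j)}\le\eta$ such that, with probability at least $1-\delta$, every $|u|\le1$ with $|A_{j-1}(\mu)u|\le\tau$ and $\|A_j(\mu)u\|_\vee\le\tau$ satisfies $|A_j(\mu)u|\le\eta$.*

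*Proof of Lemma 3.* Choose
$$\alpha=\frac{\eta^2}{27j^2K},\qquad h\le\frac{\alpha^3\delta}{24K^3},\qquad\tau=\min\Big\{\frac{\alpha h\sqrt\delta}6,\ \frac\eta3\Big(\frac{h^2}K\Big)^j\Big\},$$
and condition on the cell. Write $A=A_j(\nu)$ and $W=W_{h^2}$. Let $B$ be obtained from $A$ by projecting the last tensor index onto $W^\perp$. In this proof, brackets contract that index. Let $\mathcal E\subset\mathcal H_\ell$ be spanned by the right singular vectors of $A$ with singular value above $\alpha$, so that $\dim\mathcal E\le K^2/\alpha^2$.

For $v\in\mathcal H_\ell$, put
$$y(v)=A_{j-1}(\mu)^TB[\xi]v-\frac h3B^TBv.$$
We first show that, for a fixed unit vector $v$,
$$E|y(v)|\le2K^2h^2.\tag{8}$$
Define the matrix $Z$ by $Z\xi=B[\xi]v$. Then $\|Z\|\le h^2$ by (5), and $|Z|\le K$. Write $A_{j-1}(\mu)=A_{j-1}(\nu)+hA[\xi]+\Delta$. The first and last terms satisfy
$$E|A_{j-1}(\nu)^TZ\xi|\le Kh^2,\qquad E|\Delta^TZ\xi|\le K^2h^2,$$
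the latter by Fact 2. With $e_i$ the standard basis vectors, the middle term involves
$$A[\xi]^TZ\xi=\sum_{i,i'}\xi_i\xi_{i'}A[e_i]^TZe_{i'}.$$
Its mean is $\frac13A^TBv=\frac13B^TBv$. Its total variance is at most $\sum_i|A[e_i]^TZ|^2\le K^2h^4$. Adding the three contributions proves (8).

Sum (8) over an orthonormal basis of $\mathcal E$. By Markov's inequality, with probability at least $1-\delta$,
$$\sup_{v\in\mathcal E,\,|v|\le1}|y(v)|\le\frac{8K^4h^2}{\alpha^2\delta},\qquad|B[\xi]|\le\frac{2K}{\sqrt\delta},\qquad|A_j(\mu)-A|\le\frac{2Kh}{\sqrt\delta}\le\frac\eta3.$$
On this event, take $u$ as in the lemma and let $v=P_{\mathcal E}u$. We have $|B(u-v)|\le\alpha$ and
$$\frac h3\langle Bu,Bv\rangle=\langle A_{j-1}(\mu)u,\,B[\xi]v\rangle-\langle u,y(v)\rangle.$$
It follows that
$$|Bu|^2\le K\alpha+\frac{6K\tau}{h\sqrt\delta}+\frac{24K^4h}{\alpha^2\delta}\le3K\alpha=\Big(\frac\eta{3j}\Big)^2.$$
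Since $Au$ is symmetric, $|(I-P_W^{\otimes j})Au|\le j|Bu|\le\eta/3$. Therefore $|(I-P_W^{\otimes j})A_j(\mu)u|\le2\eta/3$. Finally,
$$|P_W^{\otimes j}A_j(\mu)u|\le(\dim W)^{j/2}\tau\le\eta/3.\qquad\Box$$

*Proof of Theorem 1.* We apply each lemma for $j=2,\dots,D$, with failure probability $\delta/(2D)$. Put $a_D=\eta$, and let $a_{j-1}$ be the threshold of Lemma 3 for order $j$ and accuracy $a_j$. Put $b_D=a_1$, and let $b_{j-1}$ be the threshold of Lemma 2 for order $j$ and accuracy $b_j$. There are fewer than $2D$ steps, each with exponent $O(D^2)$. Hence $2\tau\le b_1$ when $C$ is large enough.

Suppose that all these conclusions hold, and that (3) holds. Then $|A_0(\mu)u|\le\tau$ and $|A_1(\mu)u|\le2\tau\le b_1$. Induction with Lemma 2 gives $\|A_j(\mu)u\|_\vee\le b_j\le a_1$ for $1\le j\le D$. A second induction, with Lemma 3, gives $|A_j(\mu)u|\le a_j\le\eta$. $\Box$

*Proof of Theorem 2.* We begin with part (i). If the estimates have the prescribed accuracy, then $\|P_{V^\perp}A_1(\mu)\|\le\tau$, and every unit vector $u\perp U$ satisfies (3). Sufficiency follows from Theorem 1. The squared singular values of the first estimate sum to at most $4K^2$. Hence
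$$\dim V\le(4K/\tau)^2,\qquad\dim U\le(D+1)(4K/\tau)^{2D}.$$

We use sample means, with fresh examples in each round. By Fact 3, every averaged variable has second moment at most $(2D)!\,c^{-2D}$. Markov's inequality for the squared Frobenius error gives the stated sample size. The polynomial in (2), evaluated at $x$, is $\psi_S(x)$ times the coefficient of $t_1\cdots t_j$ in
$$\prod_{i\notin S}\Big(1+\psi_{\{i\}}(x)\sum_bt_bv_{b,i}\Big).$$
Working modulo $t_1^2,\dots,t_j^2$, this takes $O(j2^jn)$ operations.

For part (ii), let $X'$ be obtained from $X$ by resampling each coordinate with probability $1/2$. Define
$$\Sigma_{S,S'}=E\,\partial_Sm(X)\,\partial_{S'}m(X'),\qquad|S|=|S'|=\ell.$$
Each derivative is bounded by one and is computed from $2^\ell$ values of $m$. By orthogonality,
$$u^T\Sigma u=\sum_T2^{-|T|}(\partial_T\partial_um(\mu))^2\prod_{i\in T}(1-\mu_i^2).$$
Thus $\Sigma$ is positive semidefinite, and $|\nabla^j\partial_um(\mu)|^2\le K^2u^T\Sigma u$ for $j\le D$. Parseval's identity also gives
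$$\operatorname{tr}\Sigma\le c^{-\ell}\max_t\binom t\ell2^{\ell-t}\le K.$$
Estimate $\Sigma$ by a symmetric matrix, to Frobenius error $\lambda=\eta^2/(2K^2)$, and keep the eigenvectors with eigenvalue above $\lambda$. There are at most $(K/\lambda+1)^2$ of them. Every unit vector orthogonal to them has $u^T\Sigma u\le2\lambda$, as required. $\Box$

The proof of Lemma 1 uses three published results.

(a) Let $q$ be a multilinear polynomial of degree at most $d$, with coefficients $q_S$ in a Euclidean space. For independent centered variables $W_i\in[-2,2]$ and $s\ge2$,
$$(E|q(W)|^s)^{1/s}\le(2\sqrt s)^d\Big(\sum_S|q_S|^2\Big)^{1/2}.$$
This follows from Bonami's inequality (O'Donnell, 2014, Theorem 9.21) by the inequalities of Jensen and Minkowski. In particular, $E|q(X)|^4\le\Lambda(E|q(X)|^2)^2$ for $\mu\in Q$, with $\Lambda=(16/c)^{2d}$.

(b) Let a multilinear polynomial of degree $d$ in independent standardized variables have variance one and all influences at most $\beta$. Suppose that the third absolute moments of the variables are at most $b$. Replacing them by standard Gaussians changes its distribution function by $O(db^{1/3}\beta^{1/(8d)})$ (Mossel, O'Donnell and Oleszkiewicz, 2010, Theorem 2.1).

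(c) A nonzero polynomial $p$ of degree $d$ in standard Gaussians satisfies $P(|p|\le\zeta\|p\|_2)=O(d\zeta^{1/d})$ (Carbery and Wright, 2001).

*Proof of Lemma 1.* In this proof, $C$ depends only on $d$ and $c$.

*Regularization.* We use the argument of Diakonikolas, Servedio, Tan and Wan (2014), which we give for biased coordinates. Let $\mathrm{Inf}_i(p)=E\operatorname{Var}_{X_i}p$, so that $\operatorname{Var}p\le\sum_i\mathrm{Inf}_i(p)\le d\operatorname{Var}p$. Given $\beta\in(0,1)$, call $p$ *regular* if $\operatorname{Var}p>0$ and $\max_i\mathrm{Inf}_i(p)\le\beta\operatorname{Var}p$. Call it *settled* if it is regular, or if its sign takes one value with probability at least $1-\beta$.

Suppose that $\|p\|_2=1$, and order the influences decreasingly. Put $R_t=\sum_{i>t}\mathrm{Inf}_i(p)$ and $\alpha=\beta^2/(32\Lambda^2d^2)$. Let $t$ be the first index with $R_t\le\alpha$ or $\mathrm{Inf}_{t+1}(p)\le\alpha R_t$. Then $t\le\lceil\alpha^{-1}\log(d/\alpha)\rceil$. We claim that fixing the first $t$ coordinates at random leaves a settled polynomial with probability at least $1/(8\Lambda)$.

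If $R_t\le\alpha$, the conditional mean has second moment at least $1/2$. By (a) and the Paley–Zygmund inequality, its absolute value is at least $1/2$ with probability at least $1/(4\Lambda)$. The conditional variance exceeds $8\Lambda\alpha$ with probability at most $1/(8\Lambda)$. Chebyshev's inequality proves the claim in this case.

Otherwise, let $I_i$, $i>t$, be the influences after restriction. Each is the squared norm of a vector polynomial of degree at most $d$, and has mean $\mathrm{Inf}_i(p)$. By (a), we have $\sum_iI_i\ge R_t/2$ with probability at least $1/(4\Lambda)$, and $E\sum_iI_i^2\le\Lambda\alpha R_t^2$. So, with probability at least $1/(8\Lambda)$,
$$\max_iI_i\le\sqrt{8\alpha}\,\Lambda R_t\le\frac\beta d\sum_iI_i,$$
and the restriction is regular.

Repeat this construction $\lceil8\Lambda\log(1/\beta)\rceil$ times at the unsettled leaves. We obtain a decision tree of depth $\Delta\le C\beta^{-3}$ whose unsettled leaves have total probability at most $\beta$.

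*Smoothing.* Build such a tree for each $p_b$. At a regular leaf, scale the restriction $p$ to variance one and assign the function $\tanh(p/\zeta^2)$. At every other leaf, assign the more likely sign. Let $F_b$ be the sum of these functions, each multiplied by the multilinear indicator of its leaf. Then $F_b$ maps $[-1,1]^n$ into $[-1,1]$. So does $F=\Psi(F_1,\dots,F_k)$, with $\Psi$ extended multilinearly.

Define $Z$ from $X$ independently in each coordinate. With probability $1-\theta$, set $Z_i=X_i$. With probability $\theta c$, draw $Z_i$ uniformly from $[-1,1]$. Otherwise, set $Z_i=\mu_i/(1-c)$. Then $EZ=\mu$, and orthogonality gives $E(p(Z)-p(X))^2\le C\theta$ for each scaled leaf polynomial. By (b) and (c),
$$E|F(Z)-f(X)|\le Ck\big(\Delta\theta+\beta^{1/(8d)}+\zeta^{1/d}+\sqrt\theta/\zeta^2\big).$$
Choose $\beta$, $\zeta$ and then $\theta$, all at least $(\varepsilon/k)^C$, so that this is at most $\varepsilon/8$. Then $H(x)=E\{F(Z)\mid X=x\}$ satisfies $\|H-f\|_1\le\varepsilon/8$.

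The function $H$ is an average of bounded functions of the retained coordinates. A set $S$ is retained with probability $(1-\theta)^{|S|}$. By the Cauchy–Schwarz inequality and Parseval's identity, the part of $H$ of degree above $D$ has squared norm at most $(1-\theta)^D$. Choose $D\le(k/\varepsilon)^C$ so that this is at most $(\varepsilon/8)^2$, and so that $D$ exceeds $d$, $k$, $\Delta$, $1/c$, $1/\zeta$ and $1/\theta$.

*Expansion into atoms.* Let $\kappa_i=(1-\theta)(1-\mu_i^2)/(\theta c)$ if $Z_i$ was drawn uniformly, and let $\kappa_i=0$ otherwise. For a smooth function $\varphi$ of one variable,
$$E(X_i-\mu_i)\varphi(Z_i)=(1-\theta)(1-\mu_i^2)\frac{\varphi(1)-\varphi(-1)}2=E\,\kappa_i\varphi'(Z_i).$$
Apply this in each coordinate of $S$, and write $\kappa_S=\prod_{i\in S}\kappa_i$. The part of $H$ of degree at most $D$ is then
$$H^{\le D}=\sum_{|S|\le D}E\{\kappa_S\,\partial_SF(Z)\}\,\psi_S.\tag{9}$$

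Write $F=\Phi(r_1,\dots,r_N)$, where the $r_a$ are the coordinates queried in the trees and the scaled leaf polynomials. Each has degree at most $d$ and variance at most one. The function $\Phi$ is a sum, with coefficients bounded by one, of at most $2^{k(\Delta+1)}$ products. Each product has at most $k(\Delta+1)$ factors of the form $(1\pm r_a)/2$ or $\tanh(r_a/\zeta^2)$. Hence $N$, and all partial derivatives of $\Phi$ of order at most $D$ on the relevant range, are bounded by $\exp(D^{O(1)})$.

For $1\le\ell\le d$, put $u_{a,\ell}=(\kappa_S\partial_Sr_a(Z))_{|S|=\ell}\in\mathcal H_\ell$. For $j\ge1$, the chain rule gives
$$\sum_{|S|=j}\kappa_S\partial_SF(Z)\,\psi_S=\sum_{s=1}^j\frac1{s!}\sum_{a_1,\dots,a_s}\ \sum_{\ell_1+\dots+\ell_s=j}(\partial_{a_1}\cdots\partial_{a_s}\Phi)\;u_{a_1,\ell_1}\diamond\cdots\diamond u_{a_s,\ell_s}.$$
By (a) and Hölder's inequality, $E\prod_b|u_{a_b,\ell_b}|\le\exp(D^{O(1)})$. Now (4) and (9) show that $H^{\le D}/\omega$ lies in the convex hull of the atoms, which is compact and symmetric, for some $\omega\le\exp(D^{O(1)})$. $\Box$

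*Proof of Theorem 3.* Suppose first that $\mu$ is known, and that all subspaces and estimates meet their guarantees. Write $e=g-m$.

We show that Step 3 makes an update whenever some atom $u_1\cdots u_r$ has $|\langle e,u_1\cdots u_r\rangle|\ge\gamma$. This is clear for the constant atom. Otherwise, view the atom as a $\diamond$-product, and replace its factors one at a time by their projections onto the spaces $U_\ell$. By (1), applied to $g$ and to $m$, and by Fact 3, the correlation changes by at most $2D\eta\sqrt{D!}=\gamma/2$. Expanding the projections, some $\diamond$-product of basis elements has absolute correlation at least $\gamma/(2R^{D/2})$.

By (4), a random coloring of that tuple gives an atom $\phi$ with $E|\langle e,\phi\rangle|\ge2\gamma'$. Every atom satisfies $\|\phi\|_2\le c^{-D/2}\le K/2$, so $|\langle e,\phi\rangle|\le K$. Thus $|\langle e,\phi\rangle|\ge\gamma'$ with probability at least $\gamma'/K$. Using $\lceil(K/\gamma')\log(1/\delta')\rceil$ colorings for each tuple finds such an atom, except with probability $\delta'$.

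Clipping does not increase $\|g-m\|_2^2$, which is initially at most one. An update in Step 3 uses an atom with true correlation at least $\gamma'/2$, and so decreases this quantity by at least $\gamma'^2/(4K^2)$. An update in Step 4 decreases it by at least $\varepsilon^2/16$, which is larger. There are therefore at most $4K^2/\gamma'^2$ updates.

At termination, every atom has absolute correlation less than $\gamma$ with $e$. By Lemma 1, every $f\in\mathcal C_{d,k}$ satisfies $\langle e,f\rangle\le\omega\gamma+\varepsilon/2=\varepsilon$. Step 4 ensures that $\langle e,\operatorname{sgn}m\rangle\ge-\varepsilon$. Hence
$$\langle g,\operatorname{sgn}m\rangle\ge E|m|-\varepsilon\ge\langle m,f\rangle-\varepsilon\ge\langle g,f\rangle-2\varepsilon.$$
The error of a classifier $f$ is $(1-\langle g,f\rangle)/2$, so the excess error is at most $\varepsilon$.

Run Step 1 with total failure probability $\delta/4$. This fixes $R$, $\gamma'$ and the bound on the number of updates, because the dimension in Theorem 2(ii) does not depend on its confidence level. Divide a further $\delta/4$ among the later steps, and stop the algorithm if any bound is exceeded. The predictor $m$ is evaluated by replaying its updates, each at cost $Dn^{O(d)}$. The total cost is $(2/\delta)^{D^{O(D)}}n^{O(d)}$, as asserted.

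It remains to remove the knowledge of $\mu$. Let $N$ bound the number of examples used above, and fix a grid of mesh $s=c\delta/(100nN)$. Except with probability $\delta/8$, the grid cube containing $\mu$ lies inside the box of Condition B, and every $\mu_i$ is farther than $\delta s/(100n)$ from the grid points. In that case, polynomially many additional examples in $nN/(c\delta)$ identify the cube, except with probability $\delta/8$. Draw $\mu'$ uniformly from the estimated cube, and run the algorithm on fresh examples with $\mu'$ in place of $\mu$.

Outside these exceptional events, $\mu'$ can be coupled to equal a uniform draw from the intersection of the true cube with the box. Such a draw satisfies Condition B exactly. The laws of $N$ examples under $\mu$ and $\mu'$ differ by at most $Nns$ in total variation. The error of any classifier under the two laws differs by at most $ns$. Running the algorithm with accuracy $\varepsilon/2$, and taking $N\ge1/\varepsilon$, completes the proof. $\Box$

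*Proof of Proposition 1.* We use the correlation argument of Blum et al. (1994). Let $t=\lfloor1/(256\varepsilon^2)\rfloor$, and take $t$ disjoint blocks of 16 coordinates. A greedy choice gives $2^t$ sets $S$, each with one coordinate in every block, any two of which differ in at least $t/2$ blocks. Let $g_S=\prod_{i\in S}x_i$.

For every $\mu\in[-c,c]^n$, distinct targets have correlation at most $4^{-t}$ in absolute value. Their Gram matrix thus has norm at most 2. Consequently, a function bounded by one has absolute correlation at least $\tau$ with at most $2/\tau^2$ targets.

By Chebyshev's inequality, the number of negative coordinates in $S$ takes some value $w$ with probability at least $1/(4\sqrt t)\ge4\varepsilon$. The halfspaces that threshold this number at $w-1/2$ and $w+1/2$ have correlations with $g_S$ differing by at least $8\varepsilon$. One of them, or its negative, has correlation at least $4\varepsilon$. A successful output must therefore have correlation at least $2\varepsilon\ge\tau$ with $g_S$.

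Fix $\mu$ and the randomness of the algorithm. Write each query as $a(x)+yb(x)$, where $|b|\le1$, and answer with $Ea(X)$ whenever this is within the tolerance. For all but $2(q+1)/\tau^2$ targets, every answer is of this form and the resulting output fails. Averaging over the targets gives $2(q+1)/(\tau^22^t)\ge1/2$. $\Box$

## References

Alon, N., Yuster, R. and Zwick, U. (1995). Color-coding. *J. ACM* **42**.

Blais, E., O'Donnell, R. and Wimmer, K. (2010). Polynomial regression under arbitrary product distributions. *Machine Learning* **80**.

Blum, A., Furst, M., Jackson, J., Kearns, M., Mansour, Y. and Rudich, S. (1994). Weakly learning DNF and characterizing statistical query learning using Fourier analysis. *STOC*.

Carbery, A. and Wright, J. (2001). Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$. *Math. Res. Lett.* **8**.

Chandrasekaran, G., Klivans, A., Kontonis, V., Meka, R. and Stavropoulos, K. (2024). Smoothed analysis for learning concepts with low intrinsic dimension. *COLT*.

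Chandrasekaran, G., Klivans, A., Stavropoulos, K. and Vasilyan, A. (2025). A fully polynomial-time algorithm for robustly learning halfspaces over the hypercube. Preprint.

Cornacchia, E., Mikulincer, D. and Mossel, E. (2025). Low-dimensional functions are efficiently learnable under randomly biased distributions. *COLT*.

Dachman-Soled, D., Feldman, V., Tan, L.-Y., Wan, A. and Wimmer, K. (2015). Approximate resilience, monotonicity, and the complexity of agnostic learning. *SODA*.

Diakonikolas, I., Gopalan, P., Jaiswal, R., Servedio, R. and Viola, E. (2010a). Bounded independence fools halfspaces. *SIAM J. Comput.* **39**.

Diakonikolas, I., Harsha, P., Klivans, A., Meka, R., Raghavendra, P., Servedio, R. and Tan, L.-Y. (2010b). Bounding the average sensitivity and noise sensitivity of polynomial threshold functions. *STOC*.

Diakonikolas, I. and Kane, D. (2026). Statistical query lower bounds for smoothed agnostic learning. arXiv:2602.21191.

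Diakonikolas, I., Kane, D., Kontonis, V., Tzamos, C. and Zarifis, N. (2024). Agnostically learning multi-index models with queries. *FOCS*.

Diakonikolas, I., Servedio, R., Tan, L.-Y. and Wan, A. (2014). A regularity lemma and low-weight approximators for low-degree polynomial threshold functions. *Theory of Computing* **10**.

Fan, J., Feng, Y. and Song, R. (2011). Nonparametric independence screening in sparse ultra-high-dimensional additive models. *J. Amer. Statist. Assoc.* **106**.

Fan, J. and Lv, J. (2008). Sure independence screening for ultrahigh dimensional feature space. *J. Roy. Statist. Soc. B* **70**.

Feldman, V. (2010). Distribution-specific agnostic boosting. *Innovations in Computer Science*.

Gopalan, P., Hu, L., Kim, M., Reingold, O. and Wieder, U. (2023). Loss minimization through the lens of outcome indistinguishability. *ITCS*.

Gordan, P. and Noether, M. (1876). Ueber die algebraischen Formen, deren Hesse'sche Determinante identisch verschwindet. *Math. Ann.* **10**.

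Kalai, A., Klivans, A., Mansour, Y. and Servedio, R. (2008). Agnostically learning halfspaces. *SIAM J. Comput.* **37**.

Kalai, A., Samorodnitsky, A. and Teng, S.-H. (2009). Learning and smoothed analysis. *FOCS*.

Kalai, A. and Teng, S.-H. (2008). Decision trees are PAC-learnable from most product distributions: a smoothed analysis. arXiv:0812.0933.

Li, K.-C. (1992). On principal Hessian directions for data visualization and dimension reduction: another application of Stein's lemma. *J. Amer. Statist. Assoc.* **87**.

Mossel, E., O'Donnell, R. and Oleszkiewicz, K. (2010). Noise stability of functions with low influences: invariance and optimality. *Ann. of Math.* **171**.

O'Donnell, R. (2014). *Analysis of Boolean Functions*. Cambridge University Press.
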